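\documentclass{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Per}{\operatorname{Per}}

\begin{document}
\title[Arnold's problem for rational maps]{The sharp exponent in Arnold's problem on the complexity of intersections for rational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a dominant rational selfmap of a projective variety over an algebraically closed field of any characteristic. For arbitrary subvarieties $Y$ and $Y'$, we prove that the compactly supported Betti numbers of $Y\cap f^{-n}(Y')$ grow with exponent at most $\max_{i\leq \dim Y}\log\lambda_i(f)$, where the $\lambda_i(f)$ are the dynamical degrees. No genericity or transversality is assumed, and the exponent is optimal for every separable $f$. We also bound the growth of the Betti numbers of the whole set of points of period $n$, isolated or not, by the algebraic entropy. The proofs use a bound for the Betti numbers of a smooth affine variety which is linear in its degree and independent of the ambient dimension.
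\end{abstract}
\maketitle

\section{Introduction}

We study how fast the topology of an intersection can grow when a rational map is iterated. Let $k$ be an algebraically closed field of characteristic $p\geq 0$, let $X\subset\PP^M$ be an irreducible projective variety of dimension $d$, possibly singular, and let $f:X\dashrightarrow X$ be a dominant rational map. Fix a non-empty open set $U\subset X$ on which $f$ is regular, for example the complement of the indeterminacy set. Let $U_n$ be the set of $x$ such that $x,f(x),\ldots,f^{n-1}(x)\in U$. For a locally closed set $Z\subset X\times X$ we put
\[
W_n(Z)=\{x\in U_n:\ (x,f^n(x))\in Z\}.
\]
If $Z=Y\times Y'$ this is the intersection $Y\cap f^{-n}(Y')$, and if $Z$ is the diagonal it is the set $\Per_n(f)$ of points of period dividing $n$. We fix a prime $\ell\neq p$ and measure the complexity of a variety $W$ by
\[
b(W)=\sum_i\dim H^i_c(W,\mathbb{F}_\ell).
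\]
This number bounds the sum of the compactly supported $\ell$-adic Betti numbers. Over $\mathbb{C}$ it can be computed with singular cohomology.

Arnold asked for the asymptotic behavior of the Betti numbers of such intersections (\cite{arnold1} and Problem 1994-48 in \cite{arnold2}), and proved exponential bounds for smooth maps under a genericity assumption. For periodic points the question goes back to Artin-Mazur \cite{artin-mazur}. In the smooth and in the local holomorphic settings, the corresponding counts can grow arbitrarily fast (see Kaloshin \cite{kaloshin} and Gignac \cite{gignac}).

For algebraic maps some exponential bound always holds, and the problem is to find the exponent. Let $\lambda_0(f),\ldots,\lambda_d(f)$ be the dynamical degrees of $f$ (see Section 2). Bounds in terms of the degrees of the equations (Milnor \cite{milnor}, Katz \cite{katz2}) give at best $d\log\lambda_1(f)$, whereas intersection numbers grow with exponent at most $\max_i\log\lambda_i(f)$. The difficulty is that intersection numbers do not control Betti numbers linearly: a smooth plane curve of degree $D$ has $b\sim D^2$. Our main result says that the smaller exponent is nevertheless the correct one.

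\begin{theorem}\label{TheoremMain}
Let $0\leq m\leq d$, and let $Z\subset X\times X$ be a locally closed set whose projection to the first factor has dimension at most $m$. Then
\[
\limsup_{n\rightarrow\infty}\frac{1}{n}\log b(W_n(Z))\leq\max_{0\leq i\leq m}\log\lambda_i(f).
\]
\end{theorem}

There is no map for which this can be improved.

\begin{theorem}\label{TheoremSharp}
Let $0\leq m\leq d$. After replacing $k$ by an algebraically closed extension (which is unnecessary if $k=\mathbb{C}$), the following hold.

a) There is a closed set $Z$ as in Theorem \ref{TheoremMain} such that
\[
\lim_{n\rightarrow\infty}\frac{1}{n}\log b(W_n(Z))=\max_{0\leq i\leq m}\log\lambda_i(f).
\]

b) If $f$ is separable, in particular if $p=0$, we can take $Z$ of the form $Y\times Y'$.
\end{theorem}

We turn to periodic points. The number $h_a(f)=\max_i\log\lambda_i(f)$ is called the algebraic entropy of $f$.

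\begin{theorem}\label{TheoremPeriodic}
a) We have $\limsup_{n}\frac{1}{n}\log b(\Per_n(f))\leq h_a(f)$.

b) Assume that $k=\mathbb{C}$ and that $X$, $f$, $U$ and $Z$ are defined over $\mathbb{R}$. Then the bound in Theorem \ref{TheoremMain} also holds for $\sum_i\dim H^i_c(W_n(Z)(\mathbb{R}),\mathbb{F}_2)$. In particular, the number of compact connected components of $\Per_n(f)(\mathbb{R})$, isolated points included, grows with exponent at most $h_a(f)$.
\end{theorem}

Remarks:

1) The closest earlier results concern isolated periodic points. Dinh-Nguyen-Truong \cite{dinh-nguyen-truong} bounded their growth by $h_a(f)$ on compact K\"ahler manifolds. This was extended by Vu \cite{vu} and Dinh-Zhong \cite{dinh-zhong}, and recently to smooth projective varieties of any characteristic by Li \cite{li}. These authors count multiplicities, which we do not, and \cite{vu}, \cite{li} also count certain distinguished non-isolated points. Isolated points contribute only to $H^0_c$, while Theorem \ref{TheoremPeriodic} controls the cohomology in all degrees.

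2) An isolated real periodic point need not be isolated among the complex ones. Hence part b) is not covered by those results, even for isolated points.

The sets $W_n(Z)$ may be very singular. We will compare them with a bounded number of smooth varieties of orbit segments. These lie in affine spaces whose dimension grows with $n$, but their equations are simple in the following sense.

\begin{definition}\label{DefinitionPresentation}
Let $c\geq 1$. A closed set $V\subset\A^N$ has a $c$-presentation of dimension $m$ if there are polynomials $F_{m+1},\ldots,F_N$ and an $N\times N$ matrix $R$ of polynomials, all of degree at most $c$, such that:

1) $V=\{F_{m+1}=\ldots=F_N=0\}$;

2) at every point of $V$, the matrix $R$ is the inverse of the Jacobian matrix of $\Phi=(z_1,\ldots,z_m,F_{m+1},\ldots,F_N)$.
\end{definition}

Such a $V$ is smooth of pure dimension $m$, and $(z_1,\ldots,z_m):V\rightarrow\A^m$ is \'etale. We write $\deg V$ for the degree of its closure in $\PP^N$.

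\begin{theorem}\label{TheoremBetti}
There is a constant $C_m$, depending only on $m$, such that every $V\subset\A^N$ with a $c$-presentation of dimension $m$ satisfies
\[
b(V)\leq C_m(c+p)^m\deg V.
\]
\end{theorem}

Remark: In characteristic $0$ this follows quickly from the theory of polar varieties (see Seade-Tib\u{a}r-Verjovsky \cite{seade-tibar-verjovsky}; estimates by the actual degree rather than the B\'ezout number are familiar in elimination theory \cite{bank-giusti-heintz-mbakop}). In characteristic $p>0$ that argument breaks down because of wild ramification at infinity. There we use Kedlaya's method \cite{kedlaya} to make $V$ a finite \'etale cover of $\A^m$, and we bound the ramification of the cover in terms of $c$. We conclude with a variant of a theorem of Hu-Teyssier \cite{hu-teyssier} on local systems on $\A^m$, for which we give a direct proof.

For isolated periodic points on smooth $X$, Li \cite{li} obtained the more precise bound $C\max_i\deg_i(f^n)$. This is false for Betti numbers, which suggests the following question.

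{\bf Question 1.} Is $b(W_n(Z))=O(n^a\max_i\deg_i(f^n))$ for some $a$ depending only on $d$? If so, what is the smallest such $a$?

Section 2 collects facts on Betti numbers, dynamical degrees and Berkovich spaces. Section 3 treats local systems on affine space in positive characteristic. In Section 4 we construct the finite \'etale covers and the presentations of varieties of orbit segments. The theorems are proved in Section 5. The last section contains examples and a partial answer to Question 1.

\section{Preliminaries}

\subsection{Betti numbers}

The number $b(W)$ is unchanged by algebraically closed extensions of $k$. The excision and Mayer-Vietoris sequences give:

(B1) If $W'\subset W$ is closed, then each of $b(W)$, $b(W')$, $b(W\setminus W')$ is at most the sum of the other two.

(B2) If $W$ is a finite union of open subsets $O_a$, then $b(W)\leq\sum_{I\neq\emptyset}b(\bigcap_{a\in I}O_a)$.

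Let $\Lambda$ be a finite field of characteristic $\ell$, containing a primitive $p$-th root of unity if $p>0$. A local system is a locally constant \'etale sheaf $\cG$ of finite dimensional $\Lambda$-vector spaces. We write $b(W,\cG)$ and $\chi(W,\cG)$ for the sum and the alternating sum of the dimensions of the $H^i_c(W,\cG)$. Thus $b(W,\Lambda)=b(W)$. The following passage from Euler characteristics to Betti numbers is the one used by Katz \cite{katz2}.

\begin{lemma}\label{LemmaLefschetz}
Let $V\subset\A^N$ be closed and smooth of pure dimension $m\geq1$, and let $\cG$ be a local system on $V$. For a general affine hyperplane $E$,
\[
b(V,\cG)\leq|\chi(V,\cG)|+2b(V\cap E,\cG).
\]
\end{lemma}

\begin{proof}
Let $j:V\rightarrow\overline V$ be the inclusion in the projective closure. The universal hyperplane section is smooth over $\overline V$. Hence smooth base change and Deligne's generic base change theorem \cite{deligne} show that, for general $E$, the formation of $Rj_*\cG^\vee$ commutes with restriction to $\overline E$. We get exact sequences
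\[
H^i_c(\overline V\setminus\overline E,Rj_*\cG^\vee)\rightarrow H^i(V,\cG^\vee)\rightarrow H^i(V\cap E,\cG^\vee).
\]
Since $Rj_*\cG^\vee[m]$ is perverse and $\overline V\setminus\overline E$ is affine, the first group vanishes for $i<m$ by Artin's theorem \cite[\S4.1]{bbd}. The same theorem gives $H^i(V,\cG^\vee)=0$ for $i>m$. Put $h^i=\dim H^i(V,\cG^\vee)$. By Poincar\'e duality on the smooth varieties $V$ and $V\cap E$,
\[
b(V,\cG)=\sum_{i\leq m}h^i,\qquad\sum_{i<m}h^i\leq b(V\cap E,\cG),\qquad h^m\leq|\chi(V,\cG)|+\sum_{i<m}h^i.
\]
The lemma follows.
\end{proof}

We use B\'ezout's inequality in the following form (see \cite[\S12.3]{fulton}).

(B3) If $S\subset\PP^N$ has pure dimension $m$, a subset of $S$ cut out by forms of degree at most $e$, where $e\geq1$, has at most $e^m\deg S$ isolated points.

\subsection{Dynamical degrees and graphs of orbits}

Let $H$ be the hyperplane class of $X$. Let $\Gamma_n\subset X^{n+1}$ be the closure of the set of $(x,f(x),\ldots,f^n(x))$ with $x\in U_n$. Let $H_j$ be the pullback of $H$ by the $j$-th projection ($0\leq j\leq n$). These classes are nef and big on $\Gamma_n$. We put
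\[
\deg_i(f^n)=(H_0^{d-i}\cdot H_n^i),\qquad\lambda_i(f)=\lim_{n\rightarrow\infty}\deg_i(f^n)^{1/n}.
\]
The limits exist and are at least $1$ (see Dinh-Sibony \cite{dinh-sibony}, Truong \cite{truong} and Dang \cite{dang}).

We need the reverse Khovanskii-Teissier inequality (\cite{dang}, and Jiang-Li \cite{jiang-li} for the best constant). There is a constant $\kappa_d$ such that, on any projective variety of dimension $d$, for nef classes $D_1,\ldots,D_d$ and a nef and big class $A$,
\begin{equation}\label{EquationKT}
(A^d)(D_1\cdots D_d)\leq\kappa_d\,(D_1\cdots D_i\cdot A^{d-i})(A^i\cdot D_{i+1}\cdots D_d).
\end{equation}

Let $L_n=H_0+\ldots+H_n$ be the class of the Segre embedding, and put
\[
\delta_m(n)=(H_0^{d-m}\cdot L_n^m).
\]
Since the $H_j$ are nef, $\delta_m(n)$ is non-decreasing in $m$. If an irreducible closed set $Y\subset X$ meets $U_n$, let $\Gamma_n(Y)\subset\Gamma_n$ be the closure of the set of orbit segments starting in $Y\cap U_n$. Its degree is taken in the Segre embedding.

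The use of these graphs goes back to Gromov \cite{gromov}. Part b) of the next lemma is known (see \cite{dinh-sibony} and Xie \cite{xie}), and we include the short proof.

\begin{lemma}\label{LemmaGraph}
a) Let $Y\subset X$ be irreducible and closed of dimension $m$. There is a constant $C$ such that $\deg\Gamma_n(Y)\leq C\delta_m(n)$ whenever $Y$ meets $U_n$.

b) $\limsup_n\delta_m(n)^{1/n}\leq\max_{i\leq m}\lambda_i(f)$.
\end{lemma}

\begin{proof}
a) Choose irreducible closed sets $Y=Y_m\subset\ldots\subset Y_d=X$ with $\dim Y_i=i$. For $i>m$ choose a form, of degree $e_i$, which vanishes on $Y_{i-1}$ but not on $Y_i$. It gives a non-zero section of $e_iH_0$ on $\Gamma_n(Y_i)$ whose divisor contains $\Gamma_n(Y_{i-1})$. Since $H_0$ and $L_n$ are nef,
\[
(H_0^{i-1-m}\cdot L_n^m\cdot\Gamma_n(Y_{i-1}))\leq e_i\,(H_0^{i-m}\cdot L_n^m\cdot\Gamma_n(Y_i)).
\]
So we can take $C=e_{m+1}\cdots e_d$.

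b) Let $t$ be the degree of the field extension defined by $f$. Given integers $0=j_0\leq j_1\leq\ldots\leq j_d\leq n$, put
\[
I_i=t^{-j_i}(H_{j_i}^i\cdot H_{j_{i+1}}\cdots H_{j_d})\qquad(1\leq i\leq d).
\]
The projection formula gives $(H_j^d)=t^j(H^d)$ and
\[
(H_{j_i}^i\cdot H_{j_{i+1}}^{d-i})=t^{j_i}\deg_{d-i}(f^{j_{i+1}-j_i}).
\]
Hence (\ref{EquationKT}) with $A=H_{j_{i+1}}$ yields $I_i\leq\kappa_d\deg_{d-i}(f^{j_{i+1}-j_i})I_{i+1}$. As $I_d=(H^d)$ and $t^{j_1}(H^d)=\deg_d(f^{j_1})$, we obtain
\begin{equation}\label{EquationMixed}
(H_{j_1}\cdots H_{j_d})\leq\kappa_d^{d-1}\prod_{i=0}^{d-1}\deg_{d-i}(f^{j_{i+1}-j_i}).
\end{equation}
The number $\delta_m(n)$ is a sum of $(n+1)^m$ such terms, each with $j_i=0$ for $i\leq d-m$. For these terms the factors with $d-i>m$ are equal to $(H^d)$. So for every $\mu>\max_{i\leq m}\lambda_i(f)$, each term is at most $C_\mu\mu^n$.
\end{proof}

\subsection{\'Etale cohomology of Berkovich spaces}

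Let $K$ be an algebraically closed field of characteristic $p>0$, complete for a non-trivial non-archimedean absolute value. Let $D$ be the closed unit disc over $K$. We use the following results of Berkovich \cite[\S\S4--7]{berkovich} on sheaves of $\Lambda$-vector spaces.

(A1) The compactly supported cohomology of a local system on $\A^m_K$ is the same as that of its pullback to the analytic affine space.

(A2) Compactly supported cohomology has an excision sequence for an open set and its closed complement, and a Mayer-Vietoris spectral sequence for a finite cover by closed analytic domains.

(A3) If $S$ is an analytic domain in the affine space and $\mathrm{pr}:S\times D\rightarrow S$ is the projection, then the stalks of $R\mathrm{pr}_!=R\mathrm{pr}_*$ are the cohomology groups of the geometric fibers.

(A4) $H^0(D,\Lambda)=\Lambda$, and $H^i(D,\Lambda)=0$ for $i>0$.

\section{Local systems on affine space}

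In this section $p>0$. Fix a non-trivial character $\mathbb{F}_p\rightarrow\Lambda^*$. For a function $g$, let $\cL(g)$ be the corresponding rank one local system attached to the Artin-Schreier cover $y^p-y=g$. We have $\cL(g+g')\cong\cL(g)\otimes\cL(g')$.

Let $u$ be the coordinate on $D$. The cover $y^p-y=u$ of $D$ is again a closed unit disc. By (A4), the trivial character accounts for all of its cohomology, so
\begin{equation}\label{EquationDisc}
H^i(D,\cL(u))=0\quad\mbox{for all }i.
\end{equation}

A \emph{test field} is an algebraically closed extension $L$ of $k$ which is complete for a non-trivial non-archimedean absolute value that is trivial on $k$. For $x\in L^m$ we put $\|x\|=\max(1,|x_1|,\ldots,|x_m|)$.

\begin{definition}
Let $\gamma\geq0$. A local system $\cG$ on $\A^m$ has level at most $\gamma$ if, for every test field $L$, every $x\in L^m$ and every $0<\epsilon<\|x\|^{-\gamma}$, the pullback of $\cG$ to the closed polydisc of center $x$ and radius $\epsilon$ is constant.
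\end{definition}

This property is preserved by tensor products and by algebraically closed extensions of the ground field. It is also preserved by restriction to an affine hyperplane, parametrized by $m-1$ of the coordinates. Indeed the remaining coordinate is an affine function of these with coefficients of absolute value at most $1$.

If $g$ is a polynomial over $k$ of degree at most $e$, where $e\geq1$, then $\cL(g)$ has level at most $e-1$. In fact, on a polydisc as above, $g_0=g-g(x)$ satisfies $|g_0|\leq\epsilon\|x\|^{e-1}<1$, and $y=-\sum_{j\geq0}g_0^{p^j}$ solves $y^p-y=g_0$.

The next lemma is a form of the principle of stationary phase.

\begin{lemma}\label{LemmaPhase}
Let $\cG$ be a local system on $\A^m$ of rank $r$ and level at most $\gamma$. Let $e\geq\gamma+1$ be an integer prime to $p$, and put $P=x_1^e+\ldots+x_m^e$. Let $K$ be a test field and let $s\in K$ with $|s|>1$. Then
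\[
\chi(\A^m_K,\cG\otimes\cL(sP))=r(1-e)^m.
\]
\end{lemma}

\begin{proof}
Put $\cM=\cG\otimes\cL(sP)$. By (A1) we can work on the analytic affine space. Let $T$ be the open unit polydisc centered at $0$. Its complement is the union of the closed analytic domains
\[
S_i=\{|x_i|\geq1,\ |x_i|\geq|x_j|\mbox{ for all }j\}.
\]

Claim: If $S$ is the intersection of a non-empty family of the $S_i$, then $H^*_c(S,\cM)=0$.

Proof of the claim: Let $S_i$ be a member of the family. Define $a:S\times D\rightarrow S$ by keeping $x_j$ for $j\neq i$ and replacing $x_i$ by
\[
x_i\Bigl(1+\frac{u}{sx_i^e}\Bigr)^{1/e}.
\]
The binomial series converges, because $p\nmid e$ and $|u/(sx_i^e)|\leq|s|^{-1}<1$. The map $a$ preserves the absolute values of the coordinates and replaces $x_i^e$ by $x_i^e+u/s$. In particular
\begin{equation}\label{EquationShift}
sP(a(x,u))=sP(x)+u.
\end{equation}
The only $e$-th root of unity at distance less than $1$ from $1$ is $1$ itself. Hence $(x,u)\mapsto(a(x,u),u)$ is an automorphism of $S\times D$, with inverse $(x,u)\mapsto(a(x,-u),u)$. Together with (A3) and (A4), this gives
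\[
H^*_c(S\times D,a^*\cM)\cong H^*_c(S\times D,\mathrm{pr}^*\cM)\cong H^*_c(S,\cM).
\]

Now let $x$ be a geometric point of $S$, with values in a test field $L\supset K$. We have $\|x\|=|x_i|$. The map $u\mapsto a(x,u)$ sends $D_L$ into the closed polydisc of center $x$ and radius
\[
|s|^{-1}\|x\|^{1-e}<\|x\|^{-\gamma},
\]
on which $\cG$ is constant. By (\ref{EquationShift}), the restriction of $a^*\cM$ to the fiber of $\mathrm{pr}$ over $x$ is therefore $\cL(u)^{\oplus r}$. By (\ref{EquationDisc}) and (A3) we get $R\mathrm{pr}_!a^*\cM=0$, which proves the claim.

By the claim and (A2), $H^*_c(\A^m_K,\cM)\cong H^*_c(T,\cM)$. The sheaf $\cG$ is constant on every closed polydisc of center $0$ and radius less than $1$, hence on $T$. Thus
\[
H^*_c(\A^m_K,\cM)\cong H^*_c(T,\cL(sP))^{\oplus r}\cong H^*_c(\A^m_K,\cL(sP))^{\oplus r},
\]
where the second isomorphism comes from the case $\cG=\Lambda$ of the first. Finally $\chi(\A^1_K,\cL(sx^e))=1-e$ by the Grothendieck-Ogg-Shafarevich formula, and we conclude by the K\"unneth formula.
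\end{proof}

Hu-Teyssier \cite{hu-teyssier} bounded the Betti numbers of a local system on $\A^m$ by its rank times a polynomial in its logarithmic conductor at infinity, using ramification theory. The following is the corresponding statement for the level.

\begin{proposition}\label{PropositionLocalSystem}
There is a constant $C'_m$, depending only on $m$, such that every local system $\cG$ on $\A^m$ of rank $r$ and level at most $\gamma$ satisfies
\[
b(\A^m,\cG)\leq C'_m(1+\gamma)^mr.
\]
\end{proposition}

\begin{proof}
Let $\beta_m(\gamma)$ be the supremum of $b(\A^m,\cG)/r$ over all non-zero $\cG$ of level at most $\gamma$ and all algebraically closed ground fields of characteristic $p$. It is non-decreasing in $\gamma$, and $\beta_0(\gamma)=1$.

Let $m\geq1$. Choose an integer $e$ prime to $p$ with $\gamma+1\leq e<\gamma+3$, and choose $K$ and $s$ as in Lemma \ref{LemmaPhase}. For $0\leq i\leq m$ put
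\[
\cG_i=\cG\otimes\cL(s(x_1^e+\ldots+x_i^e)).
\]
By Lemma \ref{LemmaPhase}, $|\chi(\A^m_K,\cG_m)|\leq r(\gamma+2)^m$. From now on we forget the absolute value of $K$ and regard $K$ as the ground field. Then every $\cG_i$ has rank $r$ and level at most $e-1\leq\gamma+2$.

We compare $\cG_{i-1}$ with $\cG_i$. Let $\mathcal{R}^q$ be the $q$-th direct image with compact supports of $\cG_{i-1}$ under $x_i:\A^m\rightarrow\A^1$, and let $r_q$ be its generic rank. By proper base change and restriction to a general fiber,
\[
\sum_qr_q\leq r\beta_{m-1}(\gamma+2).
\]
The corresponding direct image of $\cG_i$ is $\mathcal{R}^q\otimes\cL(sx_i^e)$. The rank one sheaf $\cL(sx_i^e)$ is unramified on $\A^1$ and has break $e$ at infinity. Tensoring with it does not change the breaks at infinity which are larger than $e$, and it keeps the other breaks in $[0,e]$. So the Swan conductor of $\mathcal{R}^q$ at infinity changes by at most $er_q$. The other terms of the Grothendieck-Ogg-Shafarevich formula do not change (see \cite[Chapters 1 and 2]{katz1}). Summing over $q$, we get
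\[
|\chi(\A^m_K,\cG_i)-\chi(\A^m_K,\cG_{i-1})|\leq er\beta_{m-1}(\gamma+2).
\]
Summing over $i$ and applying Lemma \ref{LemmaLefschetz} to $\cG$, we find
\[
\beta_m(\gamma)\leq(\gamma+2)^m+\bigl(m(\gamma+3)+2\bigr)\beta_{m-1}(\gamma+2).
\]
The proposition follows by induction on $m$.
\end{proof}

\section{Finite \'etale covers and varieties of orbit segments}

\subsection{Finite \'etale covers}

As in Kedlaya \cite{kedlaya}, we make an \'etale map finite by adding $p$-th powers to it. The point for us is the bound on the level.

\begin{lemma}\label{LemmaCover}
Assume that $p>0$ and that $V\subset\A^N$ has a $c$-presentation of dimension $m\geq1$. There is a finite \'etale map $\pi:V\rightarrow\A^m$ of degree $p^m\deg V$ such that $\pi_*\Lambda$ has level at most $3c/p$.
\end{lemma}

\begin{proof}
The set $\overline V\setminus V$ has dimension at most $m-1$. So there are linear forms $l_1,\ldots,l_m$ in $z_1,\ldots,z_N$ without a common zero on it. Put $\pi_i=z_i+l_i^p$. The forms
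\[
z_0^p,\quad z_0^{p-1}z_1+l_1^p,\quad\ldots,\quad z_0^{p-1}z_m+l_m^p
\]
have no common zero on $\overline V$. They define a finite map $\overline V\rightarrow\PP^m$ of degree $p^m\deg V$ under which the preimage of $\A^m$ is $V$. Thus $\pi=(\pi_1,\ldots,\pi_m)$ is finite of this degree. The map $\Psi=(\pi_1,\ldots,\pi_m,F_{m+1},\ldots,F_N)$ has the same Jacobian matrix as $\Phi$, so $\pi$ is \'etale.

Let $L$ be a test field, let $x\in L^m$, and let $z\in V(L)$ be a preimage of $x$. Put $\rho=\|z\|$. Normalize $(1,z_1,\ldots,z_N)$ to have maximum absolute value $1$. Its reduction is a point of $\overline V$, where the above forms do not all vanish. Hence $\|x\|=\rho^p$.

Let $0<\epsilon<\|x\|^{-3c/p}=\rho^{-3c}$. Write
\[
\Psi(z+w)=\Psi(z)+D\Psi(z)w+Q(w),
\]
where $Q$ has only terms of degree at least $2$ in $w$. The coefficients of $Q$ have absolute value at most $\rho^c$. For the components $F_j$ this is because $\deg F_j\leq c$, and the other components of $Q$ are the $l_i(w)^p$. The entries of $R(z)=D\Psi(z)^{-1}$ satisfy the same bound. The equation $\Psi(z+w)=(x+u,0)$ is equivalent to
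\begin{equation}\label{EquationFixed}
w=R(z)\bigl((u,0)-Q(w)\bigr).
\end{equation}

Consider $N$-tuples $w(u)$ of analytic functions on the polydisc $|u|\leq\epsilon$, vanishing at $0$ and of norm at most $\sigma=\rho^c\epsilon$. We have $\rho^{2c}\sigma<1$. So the right hand side of (\ref{EquationFixed}) maps this complete metric space to itself, with Lipschitz constant at most $\rho^{2c}\sigma<1$. Its fixed point is a section of $\pi$, passing through $z$, over the polydisc of center $x$ and radius $\epsilon$. There is such a section through every preimage of $x$, so the cover is trivial over the polydisc.
\end{proof}

\subsection{Varieties of orbit segments}

We return to the map $f$, in any characteristic. A \emph{chart} is a pair consisting of a linear form $l$ and a homogeneous form $G$ on $\PP^M$, such that $B=X\setminus\{G=0\}$ is contained in $U$ and $l$ has no zero on $B\cup f(B)$. Given a chart, we identify $\{l\neq0\}$ with $\A^M$ and put $h=G/l^{\deg G}$. Since $B$ is the principal open set $\{h\neq0\}$ of $X\cap\A^M$, there is a polynomial map $\phi:\A^{M+1}\rightarrow\A^M$ with
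\[
f(x)=\phi(x,1/h(x))\qquad(x\in B).
\]

We call an irreducible variety \emph{standard} if it is isomorphic to one with a $c$-presentation, for some $c$. Every irreducible variety, say of dimension $m$, has a dense open subset which is standard. Indeed, by the choice of a separating transcendence basis, it has a dense open subset isomorphic to $\{F=0,\ g\neq0\}\subset\A^{m+1}$, where $\partial F/\partial z_{m+1}$ divides $g$. It then suffices to add the equation $z_{m+2}g=1$.

\begin{lemma}\label{LemmaOrbit}
Fix a chart, a standard locally closed subvariety $Y\subset X\cap\A^M$ of dimension $m$, and a polynomial $q$ on $\A^M\times\A^M$. For $n\geq1$ put
\[
V_n(Y,q)=\{x\in Y\cap U_n:\ f^j(x)\in B\mbox{ for }0\leq j<n,\ q(x,f^n(x))\neq0\}.
\]
There is a constant $C$, independent of $n$, such that $V_n(Y,q)$ is either empty or isomorphic to a variety $V$ which has a $Cn$-presentation of dimension $m$ and satisfies $\deg V\leq C\delta_m(n)$.
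\end{lemma}

\begin{proof}
Let $Y_0\subset\A^{N_0}$ have a presentation with equations $F_0$, map $\Phi_0$ and matrix $R_0$. Let $\iota:\A^{N_0}\rightarrow\A^M$ be a polynomial map inducing an isomorphism $Y_0\rightarrow Y$. We use the variables
\[
v,\ x_0,\ y_0,\ x_1,\ y_1,\ \ldots,\ y_{n-1},\ x_n,\ w,
\]
where $v\in\A^{N_0}$, $x_j\in\A^M$, and $y_j,w\in\A^1$. Let $V$ be defined by
\begin{gather*}
F_0(v)=0,\qquad x_0=\iota(v),\\
y_jh(x_j)=1,\qquad x_{j+1}=\phi(x_j,y_j)\qquad(0\leq j<n),\\
wq(x_0,x_n)=1.
\end{gather*}
The projection to $x_0$ is an isomorphism from $V$ to $V_n(Y,q)$, and the degrees of the equations are bounded independently of $n$.

With the variables and equations in this order, the Jacobian matrix of Definition \ref{DefinitionPresentation} is block lower triangular, with $2n+3$ diagonal blocks. Each diagonal block is $D\Phi_0(v)$, an identity matrix, $h(x_j)$ or $q(x_0,x_n)$. On $V$ their inverses are respectively $R_0(v)$, the identity, $y_j$ and $w$. Let $J$ be the block diagonal matrix formed by these inverses, and let $E$ be the part of the Jacobian matrix below the diagonal blocks. On $V$ the inverse of the Jacobian matrix is
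\[
R=\sum_{i=0}^{2n+2}(-JE)^iJ.
\]
Its entries have degree $O(n)$, which gives the presentation.

It remains to bound $\deg V$. We view $V$ as a dense open subset of $\Gamma_n(\overline Y)$, and now let $x_j$ denote homogeneous coordinates on the $j$-th factor. The coordinates $v$ are fixed rational functions on $\overline Y$. Let the form $\tau(x_0)$, not identically zero on $\overline Y$, be a common denominator for them. Let $q^*$ be the bihomogenization of $q$. Then
\[
\tau(x_0)\,q^*(x_0,x_n)\prod_{j=0}^{n}l(x_j)\prod_{j=0}^{n-1}G(x_j)
\]
is a common denominator for all the coordinates of $V$, and it has no zero on $V\cap\{\tau\neq0\}$. After multiplying it by powers of the $l(x_j)$, we can assume that it has multidegree $(e,\ldots,e)$ with $e$ independent of $n$. So on $V\cap\{\tau\neq0\}$ every affine hyperplane is cut out by a form of degree $e$ in the Segre coordinates.

A general choice of $m$ affine hyperplanes meets $V$ in $\deg V$ points, all in $\{\tau\neq0\}$. These points are isolated common zeros on $\Gamma_n(\overline Y)$ of the corresponding forms. By (B3) and Lemma \ref{LemmaGraph} a), $\deg V\leq e^m\deg\Gamma_n(\overline Y)\leq C\delta_m(n)$.
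\end{proof}

If we allowed an orbit to change charts at each step, we would lose an exponential factor. The next lemma shows that no change of chart is needed.

\begin{lemma}\label{LemmaCharts}
Over some algebraically closed extension of $k$ there are charts $(l_a,G_a)$, $0\leq a\leq d$, with the following property. Let $B_a=X\setminus\{G_a=0\}$. For every $n\geq1$, the open sets
\[
O_{a,n}=\{x\in U_n:\ f^j(x)\in B_a\mbox{ for }0\leq j<n\}
\]
cover $U_n$.
\end{lemma}

\begin{proof}
We construct algebraically closed fields $k=k_0\subset\ldots\subset k_{d+1}$ and charts $(l_a,G_a)$, defined over $k_{a+1}$, such that $B_a$ contains $U(k_a)$.

Given $k_a$, let $l_a$ have algebraically independent coefficients over $k_a$, and let $k'$ be an algebraic closure of the field which they generate over $k_a$. The form $l_a$ vanishes at no $k_a$-point. So the open set
\[
U'=\{x\in U:\ l_a(x)\neq0,\ l_a(f(x))\neq0\}
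\]
contains $U(k_a)$. The set $X\setminus U'$ is cut out by finitely many forms of the same positive degree over $k'$. Let $G_a$ be a linear combination of them with coefficients algebraically independent over $k'$. Then $U'(k')\subset B_a\subset U'$, as required.

Fix $n$. The set $O_{a,n}$ contains $U_n(k_a)$. The closed subset
\[
E_a=U_n\setminus\bigcup_{a'<a}O_{a',n}
\]
of $U_n$ is defined over $k_a$. Each of its irreducible components has a $k_a$-point, and therefore meets $O_{a,n}$. By induction $\dim E_a\leq d-a$, and so $E_{d+1}$ is empty.
\end{proof}

\section{Proofs of the main results}

\subsection{Proof of Theorem \ref{TheoremBetti}}

If $m=0$ then $b(V)=\deg V$, so let $m\geq1$.

a) Assume that $p>0$. By Lemma \ref{LemmaCover} and Proposition \ref{PropositionLocalSystem},
\[
b(V)=b(\A^m,\pi_*\Lambda)\leq C'_m\Bigl(1+\frac{3c}{p}\Bigr)^mp^m\deg V=C'_m(p+3c)^m\deg V.
\]

b) Assume that $p=0$. All the data are defined over a countable algebraically closed field, so we can assume that $k=\mathbb{C}$. We use the affine Lefschetz pencil formula (see \cite{seade-tibar-verjovsky}). It says that if $V'\subset\mathbb{C}^N$ is closed and smooth of pure positive dimension, then a general affine function $l$ has a finite number $\alpha$ of critical points on $V'$, all non-degenerate, and
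\[
\chi(V')-\chi(V'\cap\{l=0\})=(-1)^{\dim V'}\alpha.
\]

Choose general affine functions $l_1,\ldots,l_m$ successively, and put $V_j=V\cap\{l_1=\ldots=l_j=0\}$. These intersections are transverse, and $V_m$ consists of $\deg V$ points. For $j<m$ let $\alpha_j$ be the number of critical points of $l_{j+1}$ on $V_j$. By Lemma \ref{LemmaLefschetz},
\[
b(V_j)\leq\alpha_j+3b(V_{j+1}).
\]
The tangent space of $V$ at $z$ is spanned by the first $m$ columns of $R(z)$. The critical points in question are the points of $V_j$ where $dl_1,\ldots,dl_{j+1}$ are linearly dependent on this space. Hence they are cut out on $V$ by $l_1,\ldots,l_j$ and by minors of degree at most $mc$. By (B3), $\alpha_j\leq(mc)^m\deg V$. Therefore
\[
b(V)\leq(m+1)3^m(mc)^m\deg V.
\]

\subsection{Proof of Theorem \ref{TheoremMain}}

We will show that there is a constant $C$ such that
\begin{equation}\label{EquationPrecise}
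b(W_n(Z))\leq Cn^m\delta_m(n)\qquad(n\geq1).
\end{equation}
The theorem then follows from Lemma \ref{LemmaGraph} b).

Applying (B1) to $\overline Z$ and $\overline Z\setminus Z$, we can assume that $Z$ is closed. Neither side of (\ref{EquationPrecise}) changes when we extend $k$, so we can use the charts of Lemma \ref{LemmaCharts}. By (B2) it suffices to bound $b(W_n(Z)\cap O)$, where $O=\bigcap_{a\in I}O_{a,n}$ and $I$ is a non-empty subset of $\{0,\ldots,d\}$.

Pick $a_0\in I$. Then $(l_{a_0},\prod_{a\in I}G_a)$ is a chart with $B=\bigcap_{a\in I}B_a$, and $O$ is the set of $x\in U_n$ such that $f^j(x)\in B$ for $0\leq j<n$. We work in this chart.

Let $S$ be the first projection of $Z$. By noetherian induction, $S\cap\A^M$ has a finite filtration by closed subsets whose successive differences are standard varieties of dimension at most $m$. By (B1) it suffices to bound $b(W_n(Z)\cap O\cap Y)$ for each of these varieties $Y$.

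Let $q_1,\ldots,q_s$ be equations for $Z\cap(\A^M\times\A^M)$. In the notation of Lemma \ref{LemmaOrbit},
\[
W_n(Z)\cap O\cap Y=V_n(Y,1)\setminus\bigcup_{i=1}^sV_n(Y,q_i).
\]
For $J\subset\{1,\ldots,s\}$ put $q_J=\prod_{i\in J}q_i$, with $q_\emptyset=1$. By (B1) and (B2),
\[
b(W_n(Z)\cap O\cap Y)\leq\sum_Jb(V_n(Y,q_J)).
\]
Let $m'=\dim Y\leq m$. By Lemma \ref{LemmaOrbit} and Theorem \ref{TheoremBetti}, each term is $O(n^{m'}\delta_{m'}(n))$, and hence $O(n^m\delta_m(n))$. The finitely many choices of $I$, $Y$ and $J$ do not depend on $n$. This proves (\ref{EquationPrecise}).

\subsection{Proof of Theorem \ref{TheoremSharp}}

Let $k_0\subset k$ be a finitely generated field over which $X$, $f$ and $U$ are defined. We take the coefficients of all the forms below to be algebraically independent over $k_0$. This is possible in $\mathbb{C}$, and in general after extending $k$.

a) Let $Z$ be cut out in $X\times X$ by $d-m$ linear forms in $x$ and $m$ bilinear forms in $(x,x')$. Its first projection has dimension at most $m$.

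Let $\Sigma$ be the graph of $f^n$ over the smooth locus of $U_n$, and let $\overline\Sigma$ be its closure in $X\times X$. The set $\overline\Sigma\setminus\Sigma$ is defined over $k_0$ and has dimension less than $d$. The two linear systems have no base points, so $Z$ does not meet this set. Both the first projection and the Segre map are immersions on $\Sigma$. By Bertini's theorem $Z\cap\Sigma$ is therefore finite and reduced. Hence
\[
b(W_n(Z))=(H_0^{d-m}\cdot(H_0+H_n)^m)=\sum_{i=0}^m\binom{m}{i}\deg_i(f^n)
\]
for every $n\geq1$, which proves a).

b) Choose $i\leq m$ with $\lambda_i(f)$ maximal. Let $Y$ and $Y'$ be cut out in $X$ by $d-i$ and $i$ linear forms respectively. Since $f$ is separable, we can shrink $\Sigma$ so that its second projection is unramified. Bertini's smoothness theorem holds for unramified maps to projective space in every characteristic \cite[Th\'eor\`eme 6.3]{jouanolou}. The argument in a) then gives $b(W_n(Y\times Y'))=\deg_i(f^n)$.

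\subsection{Proof of Theorem \ref{TheoremPeriodic}}

Part a) is Theorem \ref{TheoremMain} for the diagonal, with $m=d$.

For b), take $\ell=2$ and put $W=W_n(Z)$. The Smith inequality \cite[Chapter III]{bredon}, applied to complex conjugation on the compact pair $(\overline W(\mathbb{C}),(\overline W\setminus W)(\mathbb{C}))$, gives
\[
\sum_i\dim H^i_c(W(\mathbb{R}),\mathbb{F}_2)\leq\sum_i\dim H^i_c(W(\mathbb{C}),\mathbb{F}_2)=b(W).
\]
So Theorem \ref{TheoremMain} applies. The last assertion holds because $\dim H^0_c(W(\mathbb{R}),\mathbb{F}_2)$ is the number of compact connected components of $W(\mathbb{R})$.

\section{Examples and comments on Question 1}

We do not know the answer to Question 1 in general, but our proof gives the following partial answer. Suppose that $\deg_i(f^n)$ is comparable to $\lambda_i(f)^n$, up to constant factors, for every $i$. Then (\ref{EquationMixed}) and (\ref{EquationPrecise}) give
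\[
b(W_n(Z))\leq Cn^{2m}\max_{i\leq m}\deg_i(f^n).
\]

Example 1: Some power of $n$ is necessary. Let $k=\mathbb{C}$, $X=\PP^2$, $U=\A^2$ and $f(z,t)=(z^2+t,t)$. Then $\deg_1(f^n)=\deg_2(f^n)=2^n$. By Bousch \cite{bousch}, the curve $\Per_n(f)$ has an irreducible component whose geometric genus is asymptotic to $n2^{n-2}$. Since $b(\Per_n(f))$ is at least twice this genus, Question 1 requires $a\geq1$ when $d=2$. This map has no isolated periodic points, and yet equality holds in Theorem \ref{TheoremPeriodic} a). The degree of the equation of $\Per_n(f)$ alone would only give the bound $O(4^n)$.

Example 2: Separability cannot be dropped in Theorem \ref{TheoremSharp} b). Let $f$ be the map of $\PP^d$ which raises the coordinates to the power $p>0$. The set $f^{-n}(Y')$ is defined by the equations of $Y'$ with their coefficients replaced by their $p^n$-th roots. So $b(Y\cap f^{-n}(Y'))$ is bounded for all closed sets $Y$ and $Y'$. On the other hand $\Per_n(f)=\PP^d(\mathbb{F}_{p^n})$, so the diagonal attains the exponent $h_a(f)=d\log p$.

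\begin{thebibliography}{99}

\bibitem{arnold1} V.~I. Arnold, \emph{Dynamics of complexity of intersections}, Bol. Soc. Brasil. Mat. 21 (1990), 1--10.

\bibitem{arnold2} V.~I. Arnold, \emph{Arnold's problems}, Springer and Phasis, 2004.

\bibitem{artin-mazur} M. Artin and B. Mazur, \emph{On periodic points}, Ann. of Math. 81 (1965), 82--99.

\bibitem{bank-giusti-heintz-mbakop} B. Bank, M. Giusti, J. Heintz and G.~M. Mbakop, \emph{Polar varieties and efficient real elimination}, Math. Z. 238 (2001), 115--144.

\bibitem{bbd} A. Beilinson, J. Bernstein and P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).

\bibitem{berkovich} V.~G. Berkovich, \emph{\'Etale cohomology for non-Archimedean analytic spaces}, Publ. Math. IH\'ES 78 (1993), 5--161.

\bibitem{bousch} T. Bousch, \emph{Sur quelques probl\`emes de dynamique holomorphe}, thesis, Universit\'e Paris-Sud, 1992.

\bibitem{bredon} G.~E. Bredon, \emph{Introduction to compact transformation groups}, Academic Press, 1972.

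\bibitem{dang} N.-B. Dang, \emph{Degrees of iterates of rational maps on normal projective varieties}, Proc. Lond. Math. Soc. 121 (2020), 1268--1310.

\bibitem{deligne} P. Deligne, \emph{Th\'eor\`emes de finitude en cohomologie $\ell$-adique}, in SGA $4\frac12$, Lecture Notes in Math. 569, Springer, 1977.

\bibitem{dinh-nguyen-truong} T.-C. Dinh, V.-A. Nguyen and T.~T. Truong, \emph{Growth of the number of periodic points for meromorphic maps}, Bull. Lond. Math. Soc. 49 (2017), 947--964.

\bibitem{dinh-sibony} T.-C. Dinh and N. Sibony, \emph{Une borne sup\'erieure pour l'entropie topologique d'une application rationnelle}, Ann. of Math. 161 (2005), 1637--1644.

\bibitem{dinh-zhong} T.-C. Dinh and G. Zhong, \emph{Periodic points for meromorphic self-maps of Fujiki varieties}, arXiv:2312.02533.

\bibitem{fulton} W. Fulton, \emph{Intersection theory}, second edition, Springer, 1998.

\bibitem{gignac} W. Gignac, \emph{On the growth of local intersection multiplicities in holomorphic dynamics: a conjecture of Arnold}, arXiv:1212.5272.

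\bibitem{gromov} M. Gromov, \emph{On the entropy of holomorphic maps}, Enseign. Math. 49 (2003), 217--235.

\bibitem{hu-teyssier} H. Hu and J.-B. Teyssier, \emph{Estimates for Betti numbers and relative Hermite-Minkowski theorem for perverse sheaves}, preprint, 2025.

\bibitem{jiang-li} C. Jiang and Z. Li, \emph{Algebraic reverse Khovanskii-Teissier inequality via Okounkov bodies}, Math. Z. 305 (2023).

\bibitem{jouanolou} J.-P. Jouanolou, \emph{Th\'eor\`emes de Bertini et applications}, Progr. Math. 42, Birkh\"auser, 1983.

\bibitem{kaloshin} V. Kaloshin, \emph{Generic diffeomorphisms with superexponential growth of number of periodic orbits}, Comm. Math. Phys. 211 (2000), 253--271.

\bibitem{katz1} N.~M. Katz, \emph{Gauss sums, Kloosterman sums, and monodromy groups}, Ann. of Math. Studies 116, Princeton University Press, 1988.

\bibitem{katz2} N.~M. Katz, \emph{Sums of Betti numbers in arbitrary characteristic}, Finite Fields Appl. 7 (2001), 29--44.

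\bibitem{kedlaya} K.~S. Kedlaya, \emph{More \'etale covers of affine spaces in positive characteristic}, J. Algebraic Geom. 14 (2005), 187--192.

\bibitem{li} X. Li, \emph{Counting periodic points of rational self-maps of projective varieties}, arXiv:2611.32875.

\bibitem{milnor} J. Milnor, \emph{On the Betti numbers of real varieties}, Proc. Amer. Math. Soc. 15 (1964), 275--280.

\bibitem{seade-tibar-verjovsky} J. Seade, M. Tib\u{a}r and A. Verjovsky, \emph{Global Euler obstruction and polar invariants}, Math. Ann. 333 (2005), 393--403.

\bibitem{truong} T.~T. Truong, \emph{Relative dynamical degrees of correspondences over a field of arbitrary characteristic}, J. Reine Angew. Math. 758 (2020), 139--182.

\bibitem{vu} D.-V. Vu, \emph{Densities of currents and complex dynamics}, arXiv:1902.00666.

\bibitem{xie} J. Xie, \emph{Algebraic dynamics and recursive inequalities}, arXiv:2402.12678.

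\end{thebibliography}

\end{document}
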